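\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\operatorname{SL}(2,\mathbb R)}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\const}{\mathit{const}}
\newcommand{\carea}{c_{\mathit{area}}}
\newcommand{\Narea}{N_{\mathit{area}}}
\newcommand{\Nsc}{N_{\mathit{sc}}}
\newcommand{\scone}{s_{\mathit{cone}}}
\newcommand{\scyl}{s_{\mathit{cyl}}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem*{SVTheorem}{Siegel--Veech Formula}
\newtheorem*{BackgroundTheorem}{Background Theorem}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
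\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem{Example}{Example}[section]

\begin{document}

\title[Lyapunov exponents and the Schiffer kernel]
{A short proof of the Eskin--Kontsevich--Zorich formula for the sum of
Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 30F30, 32G15; Secondary 30C40, 37D25}
\keywords{Teichm\"uller geodesic flow, Lyapunov exponent,
Siegel--Veech constant, Schiffer kernel}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Strata of Abelian and quadratic differentials}

A \emph{flat surface} $S$ consists of a compact connected Riemann
surface $X$ of genus $g$, a nonzero meromorphic quadratic differential
$q$ with at most simple poles, and a nonempty finite set
$\Sigma=\{P_1,\dots,P_n\}$ containing all zeroes and poles of $q$. The
order of $q$ at $P_j$ is $d_j\ge-1$; order $0$ means a marked point.
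Away from $\Sigma$ there are \emph{flat coordinates} $z$, in which
$q=dz^2$. They are unique up to $z\mapsto\pm z+c$. The metric $|dz|^2$
has cone angle $2\pi\alpha_j$ at $P_j$, where
$$
\alpha_j=\frac{d_j+2}{2}\,.
$$
Its area element is denoted by $dA$. All our surfaces have area one.

The surfaces with given orders form the stratum
$\cQ_1(d_1,\dots,d_n)$. We allow $q$ to be the square of an Abelian
differential $\omega$. The map $\omega\mapsto\omega^2$ sends the
stratum $\cH_1(m_1,\dots,m_n)$ of Abelian differentials with zeroes of
degrees $m_j$ to $\cQ_1(2m_1,\dots,2m_n)$, and then $\alpha_j=m_j+1$.
In this way both kinds of strata are treated at once.

\subsection{Action of the linear group}

A matrix $M\in\SL$ acts on $\C=\R^2$. Composing the flat coordinates of
$S$ with $M$ gives a new flat surface $MS$. It has the same points, the
same set $\Sigma$, the same straight segments and the same area element
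as $S$. We write $r_\theta$ for the rotation by $\theta$, and
$G_t=\operatorname{diag}(e^t,e^{-t})$ for the Teichm\"uller flow. Every
matrix in $\SL$ is uniquely a product $r_\theta M_\mu$, where
$$
M_\mu(z)=\frac{z+\mu\bar z}{\sqrt{1-|\mu|^2}}\,,
\qquad \mu\in\mathbb D=\{|\mu|<1\}\,.
$$
Throughout the paper $\nu$ is an ergodic $\SL$-invariant probability
measure on a stratum.

\subsection{Hodge bundle and Lyapunov exponents}
\label{ss:exponents}

The Hodge norm of a class in $H^1(X,\R)$ is the smallest $L^2$-norm of
a closed form representing it. Let $A_t(S)$ be the identity map of
$H^1(X,\R)$, with the Hodge norm of $S$ on the source and that of
$G_tS$ on the target. The Lyapunov exponents
$\lambda_1\ge\dots\ge\lambda_{2g}$ of the Hodge bundle are determined
by
\begin{equation}
\label{eq:exponents}
\lambda_1+\dots+\lambda_k=
\lim_{t\to+\infty}\frac1t\int\log\|\wedge^kA_t(S)\|\,d\nu(S)\,.
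\end{equation}
Since $A_t$ is symplectic, the spectrum is symmetric about $0$. Since
$G_t$ preserves area and stretches covectors by at most $e^t$, we have
$\|A_t\|\le e^t$ for $t\ge0$. When $q=\omega^2$, the class of
$\Im\omega$ is stretched by exactly $e^t$, so $\lambda_1=1$.

\subsection{Siegel--Veech constants}

A straight segment $\sigma$ has a holonomy vector $v_\sigma\in\C$,
defined up to sign. A \emph{saddle connection} is a segment which meets
$\Sigma$ exactly at its endpoints. By a \emph{cylinder} $C$ we mean a
maximal open cylinder of parallel closed geodesics in
$S\setminus\Sigma$. We denote by $\pm v_C$ their holonomy and by
$w_C=|v_C|$ their length. Each of the two boundary circles of $C$ is a
chain of saddle connections. Let $\Nsc(S,L)$ be the number of saddle
connections of length at most $L$, and let
$$
\Narea(S,L)=\sum_{w_C\le L}\Area(C)\,.
$$
The following result is the only input from the dynamics on strata that
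we use. See \cite{Veech}, \cite[Theorem~2.2]{EM} and \cite{Vorobets}.

\begin{SVTheorem}
There are finite constants $c_{\mathit{sc}}(\nu)$ and $\carea(\nu)$
such that for all $L>0$
\begin{equation}
\label{eq:SV}
\int\Nsc(S,L)\,d\nu=\pi L^2c_{\mathit{sc}}(\nu)\,,\qquad
\int\Narea(S,L)\,d\nu=\pi L^2\carea(\nu)\,.
\end{equation}
\end{SVTheorem}

Let $\ell=\ell(S)$ be the minimum of $1$ and the length of the shortest
saddle connection. By~\eqref{eq:SV} we have
$\nu\{\ell<\varepsilon\}\le\pi c_{\mathit{sc}}\varepsilon^2$ for
$\varepsilon\le1$. Hence
\begin{equation}
\label{eq:L1}
|\log\ell(S)|\ \text{ and }\ \Nsc(S,2)\ \text{ belong to }L^1(\nu)\,.
\end{equation}

\section{Sum of Lyapunov exponents for $\SL$-invariant measures}

\subsection{Historical remarks}

M.~Kontsevich \cite{Kontsevich} and G.~Forni \cite{Forni} expressed
$\lambda_1+\dots+\lambda_g$ as the average curvature of the determinant
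of the Hodge bundle. A.~Eskin, M.~Kontsevich and A.~Zorich \cite{EKZ}
evaluated this average; see also the exposition \cite{GH}. Their proof
passes from the curvature to the determinant of the flat Laplacian by
an analytic Riemann--Roch theorem, and then to the hyperbolic
determinant by the Polyakov formula. It uses the results of K.~Rafi and
R.~Lundelius on degenerating surfaces, and it ends with a cutoff
argument that needs a regularity hypothesis on the measure. That
hypothesis was later shown to hold always \cite{AMY}.

For Teichm\"uller curves the formula can be obtained from relations
between divisor classes \cite{Chen}, \cite{CM}. The
intersection-theoretic results of \cite{CGM} on invariant submanifolds
of higher dimension take the formula as an input. We know of no proof
in full generality other than that of \cite{EKZ}.

The proof given here works with a single function $s(x)$ on the flat
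surface: the constant term of the Schiffer kernel in a flat coordinate.
The integral over the surface of its derivative along the Teichm\"uller
disc is a multiple of the curvature. One $L^2$ inequality shows that,
up to an integrable error, $s$ is a sum of terms $1/v^2$ attached to
conical points and to cylinders. Both terms of the formula then come
from the same integral over the plane. No determinant of a Laplacian,
hyperbolic metric on the surface or compactification of moduli space
appears, and neither regularity nor the affine structure of $\nu$ is
used.

Several ingredients have a history. The closest earlier work is that of
A.~Kokotov and D.~Korotkin \cite{KK} and of D.~Korotkin and P.~Zograf
\cite{KZ}. They define a tau function by means of the difference between
the Bergman projective connection and the flat one, and \cite{KZ}
recovers the first term of the formula from the homogeneity of this
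function. Our $s$ is the same difference with Schiffer's normalization
in place of Bergman's; for the Schiffer connection on flat surfaces see
also \cite{HK}. Theorem~\ref{th:variation} is a version, along a
Teichm\"uller disc, of the known fact that the $\bar\partial$-derivative
of this projective structure is the Siegel form \cite{BCFP}.
Lemma~\ref{lm:comparison} belongs to the comparison theory of Bergman
and Schiffer \cite{BS}, \cite{SchifferSpencer}; see
\cite{SchippersStaubach} for a modern account. Smoothing over $\SL$ in
order to integrate by parts is also used in \cite[\S9]{EKZ}. Our
contribution is the integrable approximation of
Theorem~\ref{th:remainder} and the deduction of the formula from it.

\subsection{Sum of Lyapunov exponents}

We prove the two principal theorems of \cite{EKZ} in the following
form. The measure attached there to a regular invariant suborbifold is
by definition ergodic and invariant, so the original statements are
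included.

\begin{Theorem}[Eskin--Kontsevich--Zorich]
\label{th:abelian}
For every ergodic $\SL$-invariant probability measure $\nu$ on
$\cH_1(m_1,\dots,m_n)$ one has $\lambda_1=1$ and
$$
\lambda_1+\dots+\lambda_g=
\frac1{12}\sum_{j=1}^n\frac{m_j(m_j+2)}{m_j+1}
+\frac{\pi^2}{3}\,\carea(\nu)\,.
$$
\end{Theorem}

If $q$ is not a square, let $\hat X\to X$ be the canonical double cover,
on which $q$ becomes a square $\hat\omega^2$, and let $\hat g$ be the
genus of $\hat X$. The deck involution splits $H^1(\hat X,\R)$ into an
invariant part $H^1_+\simeq H^1(X,\R)$ and an anti-invariant part
$H^1_-$. We write $\lambda^+_1\ge\dots\ge\lambda^+_g$ and
$\lambda^-_1\ge\dots\ge\lambda^-_{\hat g-g}$ for the upper halves of
their Lyapunov spectra.

\begin{Theorem}[Eskin--Kontsevich--Zorich]
\label{th:quadratic}
Let $\nu$ be an ergodic $\SL$-invariant probability measure on
$\cQ_1(d_1,\dots,d_n)$, carried by differentials that are not squares.
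Then
\begin{align*}
\text{\rm(a)}\qquad&
\sum_k\lambda^+_k=\frac1{24}\sum_{j=1}^n\frac{d_j(d_j+4)}{d_j+2}
+\frac{\pi^2}{3}\,\carea(\nu)\,,\\
\text{\rm(b)}\qquad&
\sum_k\lambda^-_k-\sum_k\lambda^+_k=
\frac14\sum_{d_j\text{\rm\ odd}}\frac1{d_j+2}\,,
\qquad \lambda^-_1=1\,.
\end{align*}
\end{Theorem}

Theorem~\ref{th:abelian} and part (a) of Theorem~\ref{th:quadratic} are
the cases $\alpha_j=m_j+1$ and $\alpha_j=(d_j+2)/2$ of one identity,
\begin{equation}
\label{eq:main}
\lambda_1+\dots+\lambda_g=
\frac1{12}\sum_{j=1}^n\Big(\alpha_j-\frac1{\alpha_j}\Big)
+\frac{\pi^2}{3}\,\carea(\nu)\,,
\end{equation}
which is proved at the end of section~\ref{sec:outline}. Part (b)
follows from it as in \cite{EKZ}.

\begin{proof}[Proof of part (b) of Theorem~\ref{th:quadratic}]
Mark the preimages of $\Sigma$ on the double cover and rescale the cover
to area one. This sends $\nu$ to an ergodic invariant measure
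$\hat\nu$. Each cylinder lifts to two copies of itself, and lengths are
divided by $\sqrt2$. So $\Narea(\hat S,L)=\Narea(S,\sqrt2L)$ and
$\carea(\hat\nu)=2\carea(\nu)$. A point $P_j$ of even order has two
preimages of angle $2\pi\alpha_j$. A point of odd order has one
preimage of angle $4\pi\alpha_j$. Subtract twice the
identity~\eqref{eq:main} for $\nu$ from the same identity for
$\hat\nu$:
$$
\sum_k\lambda^-_k-\sum_k\lambda^+_k=
\frac1{12}\sum_{d_j\text{ odd}}
\Big(2\alpha_j-\frac1{2\alpha_j}-2\alpha_j+\frac2{\alpha_j}\Big)
=\sum_{d_j\text{ odd}}\frac1{8\alpha_j}\,.
$$
This is the stated sum. Finally $\lambda_1^-=1$, because
$[\Im\hat\omega]\in H^1_-$.
\end{proof}

\section{Outline of the proof}
\label{sec:outline}

In this section we deduce~\eqref{eq:main} from
Theorems~\ref{th:variation} and~\ref{th:remainder}. They are proved in
sections~\ref{sec:variation} and~\ref{sec:remainder} respectively.

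\subsection{Lyapunov exponents and the period matrix}

Fix a symplectic basis of $H_1(X,\Z)$. Let $\Pi(\mu)$ be the period
matrix of $M_\mu S$, which is holomorphic in $\mu$, and let
$Y=\Im\Pi$. Put
$$
\Lambda(S)=-\partial_\mu\partial_{\bar\mu}\log\det Y(\mu)\big|_{\mu=0}\,.
$$
A change of basis adds a harmonic function to $\log\det Y$, so it does
not affect $\Lambda$. For $g=0$ we set $\Lambda=0$.

\begin{BackgroundTheorem}[Kontsevich \cite{Kontsevich}, Forni \cite{Forni}]
One has
\begin{equation}
\label{eq:KF}
\lambda_1+\dots+\lambda_g=\int\Lambda(S)\,d\nu(S)\,.
\end{equation}
\end{BackgroundTheorem}

The short proof is recalled in Appendix~\ref{app:KF}.

\subsection{The Schiffer function}

We shall consider Borel functions $F(S,x)$ of a flat surface $S$ and a
point $x\in S\setminus\Sigma$. Call such a function \emph{smooth along
orbits} if $M\mapsto F(MS,x)$ is smooth on $\SL$ for every $(S,x)$. We
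write
$$
DF(S,x)=\partial_{\bar\mu}F(M_\mu S,x)\big|_{\mu=0}\,,\qquad
\langle F\rangle=\int d\nu(S)\int_SF(S,x)\,dA(x)\,,
$$
and we call $F$ \emph{integrable} if $\langle|F|\rangle<\infty$. The
average $\langle\,\cdot\,\rangle$ is $\SL$-invariant.

\begin{Definition}
Let $z$ be a flat coordinate centered at $x$. The \emph{Schiffer
kernel} $L_x$ is the meromorphic $1$-form on $X$ which is holomorphic
away from $x$, has an expansion
$$
L_x=\Big(\frac1{z^2}+s(S,x)+O(z)\Big)\,dz\,,
$$
and satisfies
\begin{equation}
\label{eq:orthogonal}
\pv\int_XL_x\wedge\bar\gamma=0
\quad\text{for every holomorphic $1$-form $\gamma$ on $X$.}
\end{equation}
The principal value is taken by removing the discs $|z|<\varepsilon$. We
call $s$ the \emph{Schiffer function}.
\end{Definition}

The form $L_x$ is constructed in section~\ref{ss:construction}. It is
unique, since a holomorphic form satisfying~\eqref{eq:orthogonal} is
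zero. Replacing $z$ by $cz$ multiplies the constant term by $c^{-2}$.
In particular $s$ does not depend on the sign of $z$.

\begin{Theorem}
\label{th:variation}
The function $s$ is smooth along orbits, and for every flat surface $S$
$$
\int_SDs\,dA=-\pi\Lambda(S)\,,\qquad \int_S|Ds|\,dA\le\pi g^2\,.
$$
\end{Theorem}

\subsection{The contributions of conical points and of cylinders}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$
and to $0$ on $[4,\infty)$. For $v\in\C\setminus\{0\}$ put
$$
\phi(v)=\frac{\chi(|v|^2)}{v^2}\,.
$$
This function is even, so it can be evaluated on holonomy vectors.
Define
\begin{align*}
\scone(S,x)&=\sum_{j=1}^n\kappa_j\sum_{\sigma:P_j\to x}\phi(v_\sigma)\,,
\qquad\text{where }\ \kappa_j=\frac1{12}\Big(1-\frac1{\alpha_j^2}\Big),\\
\scyl(S,x)&=\frac{\pi^2}3\sum_{C\ni x}\phi(v_C)\,.
\end{align*}
Here $\sigma$ runs over the straight segments from $P_j$ to $x$ which
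meet $\Sigma$ only at their starting point, and $C$ runs over the
cylinders containing $x$. The index sets are the same for $S$ and for
$MS$, and only finitely many of their elements have length below a
given bound. So both functions are smooth along orbits.

\begin{Theorem}
\label{th:remainder}
There is a constant, depending only on the stratum, such that for every
flat surface $S$
$$
\int_S|s-\scone-\scyl|\,dA\le
\const\cdot\big(1+|\log\ell(S)|+\Nsc(S,2)\big)\,.
$$
\end{Theorem}

Sums over segments are integrated by polar coordinates. The segments
issuing from $P_j$ are parametrized by an open subset of the infinite
cone of angle $2\pi\alpha_j$. This subset has full measure, since only
countably many rays from $P_j$ run into $\Sigma$. The map sending a
segment to its endpoint is a local isometry. Hence, for every Borel
function $h\ge0$,
\begin{equation}
\label{eq:polar}
\int_S\sum_{\sigma:P_j\to x}h(|v_\sigma|)\,dA(x)=
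2\pi\alpha_j\int_0^\infty h(r)\,r\,dr\,.
\end{equation}

\begin{Lemma}
\label{lm:models}
The functions $D\scone$ and $D\scyl$ are integrable, and
$$
\langle D\scone\rangle=-\pi\sum_{j=1}^n\alpha_j\kappa_j\,,\qquad
\langle D\scyl\rangle=-\pi\cdot\frac{\pi^2}3\,\carea(\nu)\,.
$$
\end{Lemma}

\begin{proof}
We have $M_\mu v=v+\mu\bar v+O(|\mu|^2)$ and
$|M_\mu v|^2=|v|^2+\bar\mu v^2+\mu\bar v^2+O(|\mu|^2)$. Therefore
$$
\partial_{\bar\mu}\phi(M_\mu v)\big|_{\mu=0}=\chi'(|v|^2)\,,
\qquad\text{while}\qquad
2\pi\int_0^\infty\chi'(r^2)\,r\,dr=-\pi\,.
$$
Together with~\eqref{eq:polar} this gives the first formula. Next,
$$
\int_SD\scyl\,dA=\frac{\pi^2}3\sum_C\Area(C)\,\chi'(w_C^2)\,.
$$
By~\eqref{eq:SV}, the $\nu$-average of the measure
$\sum_C\Area(C)\,\delta_{w_C}$ on $(0,\infty)$ is
$2\pi\carea(\nu)\,r\,dr$. This gives the second formula. The same
computations with $|\chi'|$ in place of $\chi'$ prove integrability.
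\end{proof}

\subsection{Integration by parts}

\begin{Lemma}
\label{lm:parts}
Let $F$ be smooth along orbits. If $F$ and $DF$ are integrable, then
$\langle DF\rangle=0$.
\end{Lemma}

\begin{proof}
Choose a smooth compactly supported function $\psi$ on $\SL$ with
integral $1$ for the Haar measure $dM$. Put
$D\psi(M)=\partial_{\bar\mu}\psi(M_\mu M)|_{\mu=0}$. The real and
imaginary parts of this vector field generate left translations, which
preserve $dM$. So $\int D\psi\,dM=0$, and for each $(S,x)$
$$
\int\psi(M)\,(DF)(MS,x)\,dM=-\int D\psi(M)\,F(MS,x)\,dM\,.
$$
Average over $(S,x)$. By Fubini's theorem and invariance, the left side
becomes $\langle DF\rangle$ and the right side becomes
$-\langle F\rangle\int D\psi\,dM=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:abelian} and of part (a) of
Theorem~\ref{th:quadratic}]
Let $F=s-\scone-\scyl$. It is integrable by
Theorem~\ref{th:remainder} and~\eqref{eq:L1}. Its derivative $DF$ is
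integrable by Theorem~\ref{th:variation} and Lemma~\ref{lm:models}.
Lemma~\ref{lm:parts} now gives
$\langle Ds\rangle=\langle D\scone\rangle+\langle D\scyl\rangle$.
Dividing by $-\pi$ we get
$$
\int\Lambda\,d\nu=\sum_{j=1}^n\alpha_j\kappa_j
+\frac{\pi^2}3\,\carea(\nu)\,.
$$
By~\eqref{eq:KF} this is~\eqref{eq:main}. The equality $\lambda_1=1$
was shown in section~\ref{ss:exponents}.
\end{proof}

\begin{Example}[Flat torus]
Take the lattice $y^{-1/2}(\Z+\tau\Z)$, where $y=\Im\tau$. The function
$s$ is constant on the torus and equals
$\frac{\pi^2}3\,yE_2(\tau)-\pi$, where $E_2$ is the Eisenstein series of
weight two. The second term gives $Ds=-\pi$, so $\Lambda=1$. As
$y\to\infty$ the first term is $\pi^2/(3v^2)+o(1)$, where $v=y^{-1/2}$
is the shortest lattice vector. This term is not integrable over the
modular surface, and it is the one that $\scyl$ removes.
Identity~\eqref{eq:main} gives the classical value $\carea=3/\pi^2$.
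\end{Example}

\section{Variation of the Schiffer function}
\label{sec:variation}

This section proves Theorem~\ref{th:variation}.

\subsection{Construction of the kernel}
\label{ss:construction}

We recall the classical construction; see \cite{Fay}. Let $a_k,b_k$ be
the symplectic basis of cycles, and let $\omega_k=f_k\,dz$ be the
holomorphic forms with $\int_{a_j}\omega_k=\delta_{jk}$. The column
vector $f=(f_1,\dots,f_g)^T$ is defined on $S\setminus\Sigma$ up to
sign. Let
$$
W_x=\big(z^{-2}+s_W(x)+O(z)\big)\,dz
$$
be the meromorphic form with no pole other than $x$ and with zero
$a$-periods. Riemann's bilinear relations give
$\int_{b_k}W_x=2\pi if_k(x)$, and then
$$
\int_X\omega_j\wedge\bar\omega_k=-2iY_{jk}\,,\qquad
\pv\int_XW_x\wedge\bar\omega_k=-2\pi if_k(x)\,.
$$
In the last relation the small circle around $x$ contributes nothing in
the limit, since
$\oint z^{-2}dz=\oint\bar z\,z^{-2}dz=0$ on $|z|=\varepsilon$. Thus
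$L_x=W_x-\pi\sum_{j,k}(Y^{-1})_{jk}f_j(x)\,\omega_k$
satisfies~\eqref{eq:orthogonal}, and
\begin{equation}
\label{eq:s}
s=s_W-\pi f^TY^{-1}f\,.
\end{equation}

\subsection{Holomorphic dependence on $\mu$}

Put $z_\mu=z+\mu\bar z$. On $\mathbb D\times X$ take the charts
$(\mu,z_\mu)$ away from $\Sigma$, and the charts
$(\mu,z_\mu^{1/\alpha_j})$ near $P_j$, where $z(P_j)=0$. The transition
maps are holomorphic. We obtain a holomorphic family of compact Riemann
surfaces $X_\mu$ over $\mathbb D$, and $X_\mu$ underlies $M_\mu S$. For
fixed $x\notin\Sigma$ the map $\mu\mapsto(\mu,x)$ is a holomorphic
section.

The space of $1$-forms on $X_\mu$ with at most a double pole at $x$ and
no other pole has dimension $g+1$ for all $\mu$. By Grauert's theorem
\cite[Chapter~10]{GR}, spaces of sections of constant dimension in such
a family form a holomorphic vector bundle. Periods, and Laurent
coefficients at $x$ in the coordinate $z_\mu$, are holomorphic linear
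functions on this bundle. The $a$-periods and the coefficient of
$z_\mu^{-2}$ trivialize it, and the dual frame is
$\omega_1,\dots,\omega_g,W_x$. Hence $\Pi(\mu)$, $f(\mu,x)$ and
$s_W(\mu,x)$ are holomorphic in $\mu$, when the last two are computed in
the coordinate $z_\mu$.

A flat coordinate on $M_\mu S$ is $z_\mu/\sqrt{1-|\mu|^2}$.
So~\eqref{eq:s} yields
\begin{equation}
\label{eq:smu}
s(r_\theta M_\mu S,x)=e^{-2i\theta}(1-|\mu|^2)
\Big(s_W(\mu,x)-\pi f(\mu,x)^TY(\mu)^{-1}f(\mu,x)\Big)\,.
\end{equation}
In particular $s$ is smooth along orbits.

\subsection{Proof of Theorem~\ref{th:variation}}

The bilinear relation for the closed forms $\omega_j(0)=f_j(0)\,dz$ and
$\omega_k(\mu)=f_k(\mu)(dz+\mu\,d\bar z)$ reads
$$
\Pi_{jk}(\mu)-\Pi_{jk}(0)=-2i\mu\int_Sf_j(0)f_k(\mu)\,dA\,.
$$
As $\mu\to0$ the functions $f_k(\mu)$ converge pointwise and stay
bounded in $L^2$, so they converge weakly. This gives Rauch's formula
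$\Pi'(0)=-2i\int_Sff^T\,dA$.

From now on $\mu=0$. Put
$$
e=Y^{-1/2}f\,,\qquad B=\int_Se\,e^T\,dA\,.
$$
The components of $e$ satisfy $\int_Se_j\bar e_k\,dA=\delta_{jk}$. The
matrix $B$ is symmetric, and $|B_{jk}|\le\int_S|e_je_k|\,dA\le1$. Since
$Y=(\Pi-\bar\Pi)/2i$, Rauch's formula gives
$$
\partial_\mu Y=-Y^{1/2}BY^{1/2}\,,\qquad
\partial_{\bar\mu}(Y^{-1})=Y^{-1/2}\bar BY^{-1/2}\,,\qquad
\partial_\mu\partial_{\bar\mu}Y=0\,.
$$
Therefore
$$
\Lambda(S)=-\partial_{\bar\mu}\tr(Y^{-1}\partial_\mu Y)=\tr(\bar BB)\,.
$$
In~\eqref{eq:smu} only $Y^{-1}$ has a nonzero $\bar\mu$-derivative at
$\mu=0$. Hence
$$
Ds=-\pi\,e^T\bar B\,e\,.
$$
Integrating over $S$ we get $\int_SDs\,dA=-\pi\tr(\bar BB)$ and
$\int_S|Ds|\,dA\le\pi g^2$. \qed

\section{The Schiffer function near conical points and in cylinders}
\label{sec:remainder}

This section proves Theorem~\ref{th:remainder}. We apply one inequality
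to three kinds of subsets of $S$: cones, cylinders and discs.

\subsection{Comparison with the sphere}

For a form $u\,dz$ or $u\,d\bar z$ we use the conformally invariant norm
$(\int|u|^2dA)^{1/2}$. For an open set $U\subset X$ and a point
$x\in U\setminus\Sigma$ let
$$
K_U(x)=\sup\big\{|u(x)|^2\ :\
u\,dz\text{ is holomorphic on }U,\ \|u\,dz\|_U\le1\big\}\,.
$$
This is the Bergman kernel on the diagonal. If the forms $\beta_k$ are
an orthogonal basis of the square integrable holomorphic forms on $U$,
then for every Borel set $V\subset U$
\begin{equation}
\label{eq:Bergman}
\int_VK_U\,dA=\sum_k\frac{\|\beta_k\|_V^2}{\|\beta_k\|_U^2}\,.
\end{equation}
We denote by $\{\zeta,z\}$ the Schwarzian derivative of a function
$\zeta$ in a flat coordinate.

\begin{Lemma}
\label{lm:comparison}
Let $U\subset X$ be open and let $\zeta:U\to\C$ be holomorphic and
injective. Then at every point of $U\setminus\Sigma$
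$$
\big|s-\tfrac16\{\zeta,z\}\big|\le2\pi K_U\,.
$$
\end{Lemma}

\begin{proof}
Fix $x\in U\setminus\Sigma$ and a flat coordinate $z$ centered at $x$.
By means of $\zeta$, regard $U$ also as a subset of the Riemann sphere.
On the sphere consider the form
$$
\tilde L_x=\frac{\zeta'(x)\,d\zeta}{(\zeta-\zeta(x))^2}
=\Big(\frac1{z^2}+\frac16\{\zeta,z\}(x)+O(z)\Big)\,dz\,,
$$
whose only pole is $x$. The difference $\beta=L_x-\tilde L_x$ is
holomorphic on $U$, and $\beta/dz$ equals $s-\frac16\{\zeta,z\}$ at
$x$. So it suffices to show that $\|\beta\|_U\le2\pi K_U(x)^{1/2}$.

Let $\eta$ be a smooth $(0,1)$-form with compact support in $U$. Its
Hodge decomposition on $X$ is $\eta=\bar\partial h+\bar\gamma$, where
$h$ is a smooth function and $\gamma$ is a holomorphic form. The two
summands are orthogonal, and $\int_Xdh\wedge d\bar h=0$. Hence
$\|\partial h\|=\|\bar\partial h\|\le\|\eta\|$.
By~\eqref{eq:orthogonal} and Stokes' theorem,
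$$
\pv\int_XL_x\wedge\eta=\pv\int_XL_x\wedge dh
=\lim_{\varepsilon\to0}\oint_{|z|=\varepsilon}h\,L_x
=2\pi i\,\partial_zh(x)\,.
$$
On the sphere we have in the same way $\eta=\bar\partial\tilde h$ with
$\|\partial\tilde h\|=\|\eta\|$, and
$\pv\int\tilde L_x\wedge\eta=2\pi i\,\partial_z\tilde h(x)$.

On $U$ we have $\bar\partial(h-\tilde h)=-\bar\gamma$, which is closed.
So $\partial(h-\tilde h)$ is a holomorphic form on $U$, of norm at most
$2\|\eta\|$. By the definition of $K_U$,
$$
\Big|\int_U\beta\wedge\eta\Big|=2\pi\,|\partial_z(h-\tilde h)(x)|
\le4\pi K_U(x)^{1/2}\,\|\eta\|\,.
$$
Since $dz\wedge d\bar z=-2i\,dA$, the supremum of the left side over all
$\eta$ of norm one is $2\|\beta\|_U$.
\end{proof}

\subsection{Decomposition of the surface}

Let $\rho(x)$ be the distance from $x$ to $\Sigma$. Let $U_j$ and $V_j$
be the open balls about $P_j$ of radii $\ell/2$ and $\ell/4$. No saddle
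connection is shorter than $\ell$, so the $U_j$ are disjoint embedded
Euclidean cones.

The \emph{core} $C'$ of a cylinder $C$ is the set of points of $C$ at
distance more than $w_C$ from both boundary circles. It may be empty.
In all cases
\begin{equation}
\label{eq:core}
\Area(C\setminus C')\le2w_C^2\,.
\end{equation}
If $C'$ is nonempty, then $w_C<1$, because $\Area(C)\le1$. A saddle
connection borders at most two cylinders, so there are at most
$2\Nsc(S,2)$ cylinders with $w_C\le2$. Let $E$ be the complement of the
union of all the $V_j$ and all the cores.

\begin{Lemma}
\label{lm:decomposition}
The sets $V_j$ and the cores are pairwise disjoint. If $x\in E$, then
$\rho(x)\ge\ell/4$ and $x$ is the center of an embedded Euclidean disc
of radius $\rho(x)/4$.
\end{Lemma}

\begin{proof}
On $C'$ we have $\rho>w_C\ge\ell$, so $C'$ misses every $V_j$. Suppose
that $x\in C_1'\cap C_2'$ and $w_{C_1}\le w_{C_2}$. The closed geodesic
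of $C_1$ through $x$ is too short to leave $C_2$. It is therefore one
of the closed geodesics filling $C_2$, and $C_1=C_2$.

Let $x\in E$ and $\rho=\rho(x)$. Clearly $\rho\ge\ell/4$. The
exponential map at $x$ is a local isometry from the disc $|z|<\rho$ to
$S\setminus\Sigma$. Suppose it identifies two distinct points of the
disc $|z|<\rho/4$. The segment between them maps to a geodesic loop of
length less than $\rho/2$. The linear holonomy is $\pm1$, so the final
velocity of this loop is plus or minus the initial one. With the minus
sign the loop would coincide with its own reverse, and its velocity
would vanish at the midpoint. So the loop is a closed geodesic. It lies
in a cylinder $C$ with $w_C<\rho/2$, and $C$ meets the ball of radius
$\rho/4$ about $x$.

Every point of $\partial C$ is within $w_C/2<\rho/4$ of $\Sigma$, and
hence is more than $3\rho/4$ away from $x$. The ball of radius
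$3\rho/4$ about $x$ is connected, meets $C$ and misses $\partial C$, so
it lies in $C$. As $3\rho/4>w_C$, we get $x\in C'$. This contradicts
$x\in E$.
\end{proof}

On $U_j$ let $z$ be the flat coordinate vanishing at $P_j$; its square
is single valued. Define a function $s_0$ on $S\setminus\Sigma$ by
$$
s_0=\frac{\kappa_j}{z^2}\ \text{ on }V_j\,,\qquad
s_0=\frac{\pi^2}{3v_C^2}\ \text{ on }C'\,,\qquad
s_0=0\ \text{ on }E\,.
$$

\subsection{Proof of Theorem~\ref{th:remainder}}

We bound the integrals of $|s-s_0|$ and of $|\scone+\scyl-s_0|$.
\smallskip

\noindent\textbf{Cones.}
The function $\zeta=(2z/\ell)^{1/\alpha_j}$ maps $U_j$ conformally onto
the unit disc, and maps $V_j$ onto the disc of radius
$2^{-1/\alpha_j}$. We have $\frac16\{\zeta,z\}=\kappa_j/z^2$. Apply
Lemma~\ref{lm:comparison}, and then~\eqref{eq:Bergman} with the basis
$d(\zeta^k)$, $k\ge1$:
\begin{equation}
\label{eq:cones}
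\int_{V_j}|s-s_0|\,dA\le2\pi\sum_{k\ge1}2^{-2k/\alpha_j}\,.
\end{equation}

\noindent\textbf{Cylinders.}
The function $\zeta=\exp(2\pi iz/v_C)$ maps $C$ conformally onto a
round annulus, and $\frac16\{\zeta,z\}=\pi^2/(3v_C^2)$. The forms
$\beta_k=\zeta^k\,dz$, $k\in\Z$, are an orthogonal basis. If we shift
$C'$ by the distance $w_C$ towards either end of $C$, it stays in $C$.
One of these two shifts multiplies $|\zeta|^{2k}$ by $e^{4\pi|k|}$.
Hence $\|\beta_k\|_{C'}^2\le e^{-4\pi|k|}\|\beta_k\|_C^2$, and
Lemma~\ref{lm:comparison} and~\eqref{eq:Bergman} give
\begin{equation}
\label{eq:cylinders}
\int_{C'}|s-s_0|\,dA\le2\pi\sum_{k\in\Z}e^{-4\pi|k|}\,.
\end{equation}
There are at most $2\Nsc(S,2)$ nonempty cores.
\smallskip

\noindent\textbf{Discs.}
For $x\in E$ let $U$ be the disc of radius $r=\rho(x)/4$ given by
Lemma~\ref{lm:decomposition}, and let $\zeta=z$. Then
$K_U(x)=1/(\pi r^2)$, so $|s(x)|\le32/\rho(x)^2$ by
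Lemma~\ref{lm:comparison}. Each point $x$ is the endpoint of a segment
of length $\rho(x)$ issuing from $\Sigma$. We use~\eqref{eq:polar} on
the set where $\rho\le1$, and $\Area(S)=1$ on the rest:
\begin{equation}
\label{eq:discs}
\int_E|s-s_0|\,dA\le32\int_{\rho\ge\ell/4}\frac{dA}{\rho^2}
\le32\Big(1+2\pi\log\frac4\ell\,\sum_j\alpha_j\Big)\,.
\end{equation}

\noindent\textbf{The remaining terms of the two sums.}
A segment from $P_j$ to $x$ of length less than $\ell/4$ exists exactly
when $x\in V_j$. It is then unique, and it contributes $\kappa_j/z^2$ to
$\scone$. A cylinder with $x\in C'$ contributes $\pi^2/(3v_C^2)$ to
$\scyl$. These terms add up to $s_0$. So $\scone+\scyl-s_0$ consists of
the terms with $|v_\sigma|\ge\ell/4$ and of the terms with
$x\in C\setminus C'$. We have $|\phi(v)|\le|v|^{-2}$, and $\phi(v)=0$
for $|v|\ge2$. By~\eqref{eq:polar} and~\eqref{eq:core},
\begin{equation}
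\label{eq:rest}
\int_S|\scone+\scyl-s_0|\,dA\le
2\pi\log\frac8\ell\,\sum_j\alpha_j|\kappa_j|
+\frac{4\pi^2}3\,\Nsc(S,2)\,.
\end{equation}

Adding~\eqref{eq:cones} for all $j$, \eqref{eq:cylinders} for all
nonempty cores, \eqref{eq:discs} and~\eqref{eq:rest}, we obtain
Theorem~\ref{th:remainder}. \qed

\appendix

\section{The Kontsevich--Forni formula}
\label{app:KF}

We prove~\eqref{eq:KF}, following the argument of \cite{Kontsevich} and
\cite{Forni}. Let $g\ge1$. The function $\Lambda$ is bounded, by
Theorem~\ref{th:variation}.

Give $\mathbb D$ the metric $|d\mu|^2/(1-|\mu|^2)^2$, with Laplacian
$\Delta=4(1-|\mu|^2)^2\partial_\mu\partial_{\bar\mu}$. The disc
$\mathbb D_t=\{|\mu|<\tanh t\}$ has radius $t$, area $\pi\sinh^2t$ and
perimeter $\pi\sinh2t$. Its boundary consists of the $\mu$ with
$M_\mu=r_{-\theta}G_tr_\theta$ for some $\theta$. Replacing $S$ by
another point of its orbit changes the parameter $\mu$ by an isometry.
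Hence $\Delta\log\det Y(\mu)=-4\Lambda(M_\mu S)$ for all $\mu$.

Let $\xi\in\wedge^gH^1(X,\R)$ be the product of a basis of a Lagrangian
subspace, and let $\|\xi\|_\mu$ be its Hodge norm on $M_\mu S$. Choose a
real symplectic basis of $H_1(X,\R)$ whose $a$-cycles are Poincar\'e
dual to the factors of $\xi$. Use it to define $\omega_k$ and $Y$; this
only adds a harmonic function to $\log\det Y$. Up to sign, the factors
of $\xi$ are the classes $\sum_k(Y^{-1})_{jk}[\Im\omega_k]$, and their
Gram matrix is $Y^{-1}$. So $\log\|\xi\|_\mu=-\frac12\log\det Y(\mu)$
has Laplacian $2\Lambda(M_\mu S)$. For $\|\xi\|_0=1$, Green's formula
gives
\begin{equation}
\label{eq:Green}
\frac1{2\pi}\int_0^{2\pi}\log\|(\wedge^gA_t(r_\theta S))\,\xi\|\,d\theta
=\int_0^t\frac{du}{\pi\sinh2u}
\int_{\mathbb D_u}2\Lambda(M_\mu S)\,dA_{\mathit{hyp}}(\mu)\,.
\end{equation}

The unit Lagrangian $g$-vectors form one orbit of the unitary group
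$U(g)$ of the Hodge structure of $S$. For a symplectic map $A$, the
Cartan decomposition provides such a vector $\xi_A$ which is a top
singular vector of $\wedge^gA$. Thus
$$
|(\xi,\xi_A)|\cdot\|\wedge^gA\|\le\|(\wedge^gA)\,\xi\|\le\|\wedge^gA\|\,.
$$
The average of $\log|(\xi,\xi_A)|$ over $\xi$ equals
$\int_{U(g)}\log|\det\Re k|\,dk$. This number depends only on $g$, and
it is finite because $\det\Re k$ is a nonzero real analytic function on
a compact connected manifold. Now average~\eqref{eq:Green} first over
$\xi$ and then over $S$. By the invariance of $\nu$,
$$
\int\log\|\wedge^gA_t\|\,d\nu
=\int_0^t\tanh u\,du\cdot\int\Lambda\,d\nu+O(1)\,.
$$
Dividing by $t$ and using~\eqref{eq:exponents} we obtain~\eqref{eq:KF}.
\qed

\end{document}
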